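\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Ht}{\mathsf{H}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\re}{Re}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Diameters of congruence manifolds]{Diameters of Congruence Hyperbolic Manifolds, Lifting in Quaternion Groups, and Small Generators}
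\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M(\q)$ run through the principal congruence covers of a closed hyperbolic orbifold of dimension $m\in\{2,3\}$ defined by a quaternion order. Spectral methods bound the diameter of $M(\q)$ by $(2+o(1))\log\vol M(\q)/(m-1)$, and give nothing better under Selberg's eigenvalue conjecture. We lower the constant $2$ to $44/25$ unconditionally, over every number field and for all levels $\q$. The bound comes from a theorem on small lifts of residue classes, which we prove by comparing two theta series. It also yields smaller generators for the congruence groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed hyperbolic $m$-manifold of volume $\mathcal V$ has diameter at least $\log \mathcal V/(m-1)-O(1)$. In a tower of covers with an optimal spectral gap, the diameter is asymptotically at most twice as large. The same factor $2$ occurs for Ramanujan graphs \cite{LPS88}. For congruence quotients it is not expected to be sharp, but a spectral gap alone does not improve it. In this article we go below the factor $2$ for the principal congruence covers attached to any quaternion division algebra that is split at some archimedean place.

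\subsection{Diameters Below the Spectral Bound}
Let $k$ be a number field with ring of integers $\oo$, let $B$ be a quaternion division algebra over $k$, and let $\OO\subset B$ be an $\oo$-order. Assume that the set $S$ of archimedean places at which $B$ splits is nonempty, and fix isomorphisms $B_v\simeq \mathrm M_2(k_v)$ for $v\in S$. Let $\Gamma$ be the group of elements of $\OO$ of reduced norm one. For a nonzero ideal $\q\subset\oo$ of norm $Q$, put
\[
\Gamma(\q)=\Gamma\cap(1+\q\OO),\qquad M(\q)=\Gamma(\q)\backslash\mathbb H_S .
\]
Here $\mathbb H_S$ is the Riemannian product of one copy of $\mathbb H^2$ for each real $v\in S$ and one copy of $\mathbb H^3$ for each complex $v\in S$, all of curvature $-1$. The orbifold $M(\q)$ is compact, and $\vol M(\q)\asymp Q^3$ by strong approximation. The volume growth exponent of $\mathbb H_S$ is
\[
\delta=\Big(\sum_{v\in S}[k_v:\mathbb R]^2\Big)^{1/2}.
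\]
Thus $\delta=1$ for surfaces and $\delta=2$ for $3$-manifolds.

Let $\vartheta\in[0,7/64]$ be a bound towards the archimedean Ramanujan conjecture over $k$. This means that if a unitary cuspidal representation of $\GL_2/k$ has an archimedean component induced from $(\chi|\cdot|_v^{\nu},\chi|\cdot|_v^{-\nu})$, with $\chi$ unitary and $\nu$ real, then $|\nu|\le\vartheta$. The value $\vartheta=7/64$ is admissible by \cite[Appendix 2]{Kim03} and \cite{BB11}. Selberg's conjecture over $k$ asserts that $\vartheta=0$ is admissible.

\begin{thmx}\label{A}
For every $\varepsilon>0$ and every nonzero ideal $\q$,
\begin{equation}\label{eq:A}
\diam M(\q)\le\Big(\frac{5-8\vartheta}{3-6\vartheta}+\varepsilon\Big)\frac{\log\vol M(\q)}{\delta}+O(1),
\end{equation}
with an implied constant independent of $\q$. The fraction in parentheses is $44/25$ for the unconditional value $\vartheta=7/64$, and $5/3$ for $\vartheta=0$.
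\end{thmx}

For surfaces and $3$-manifolds, the lattice point estimates of Sarnak and Xue \cite{SX91} imply that almost all pairs of points lie within distance $(1+o(1))\delta^{-1}\log\vol M(\q)$; see Golubev and Kamber \cite{GK23}. Joining two such paths gives \eqref{eq:A} with the constant $2$. Steiner \cite{Ste22} obtained the constant $2$ for Eichler orders of squarefree level over $\mathbb Q$. To our knowledge, no constant smaller than $2$ was known for the spaces $M(\q)$, even assuming Selberg's conjecture.

\subsection{Lifting Every Residue Class}
Theorem \ref{A} follows from a quantitative form of strong approximation. Write $\|\cdot\|_v$ for the Frobenius norm on $\mathrm M_2(k_v)$, and put
\[
\tau=2+\frac1{2-4\vartheta}.
\]
Then $\tau=66/25$ for $\vartheta=7/64$, and $\tau=5/2$ for $\vartheta=0$.

\begin{thmx}\label{B}
For every $\varepsilon>0$ there is $Q_0$ with the following property. Let $Q\ge Q_0$, and let $T_v\ge1$, $v\in S$, be real numbers such that
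\[
\prod_{v\in S}T_v^{[k_v:\mathbb R]}\ge Q^{\tau+\varepsilon}.
\]
Then every coset of $\Gamma(\q)$ in $\Gamma$ contains an element $\gamma$ with $\|\gamma\|_v\le T_vQ^{\varepsilon}$ for all $v\in S$.
\end{thmx}

The factor $2$ in the diameter corresponds to the exponent $\tau=3$. The same threshold appears in Sardari's treatment of strong approximation for quadratic forms in four variables \cite{Sar19b}. For the analogous problem on the $3$-sphere, Browning, Kumaraswamy and Steiner \cite{BKS19} pass it by assuming a twisted form of Linnik's conjecture on sums of Kloosterman sums.

For $\SL_2(\mathbb Z)$ the optimal exponent is $2$, by Sarnak \cite{Sar15} and Kamber and Varj\'u \cite{KV23}. There one lifts the first row and then solves a linear equation for the second. This has no counterpart in a division algebra, a case that \cite{KV23} singles out in its discussion of related problems.

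\subsection{Small Generators and a Lower Bound}

\begin{cor}\label{gen}
Suppose that $S=\{v\}$. Then $\Gamma(\q)$ is generated by elements $\gamma$ satisfying
\[
\|\gamma\|_v^{[k_v:\mathbb R]}\ll_\varepsilon(\vol M(\q))^{\frac{44}{25}+\varepsilon}.
\]
\end{cor}

The earlier diameter bound gives the exponent $2+\varepsilon$. Small generators for the unit groups of varying orders are studied in \cite{CL16} and \cite{Ste22}.

In the opposite direction, the method of \cite{KV23} carries over to division algebras over $\mathbb Q$.

\begin{prop}\label{low}
Suppose that $k=\mathbb Q$ and that $\OO$ is maximal. Then
\[
\diam M(q)\ge\Big(\frac43-\varepsilon\Big)\log\vol M(q)-O_\varepsilon(1).
\]
\end{prop}

\begin{remark}
We do not determine the true constant. The analogy with Sardari's conjecture on Ramanujan graphs \cite{Sar19a} suggests that it is $4/3$. The constants in Theorems \ref{A} and \ref{B} are ineffective, since we use Siegel's lower bound for $L(1,\chi)$.
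\end{remark}

\subsection{Discussion of the Proofs}
Regard $B$ as a quadratic space under the reduced norm. A coset of $\Gamma(\q)$ determines a point $h\in\SO(B)(\A)$, and hence a theta series $\theta_h$ on $\SL_2$. The inner product $J(h)$ of a translate of $\theta_h$ with a Poincar\'e series $P$ counts the small elements of the coset. We do not evaluate $J(h)$. We show instead that it is close to $J(h')$ for a second point $h'$ at which the count is known to be large.

\subsubsection{The mean square of the theta series}
The $L^2$-norm of $\theta_h$ is controlled by the heights of the lines in $B$, measured in the lattice generated by the coset. This lattice has rank one modulo $\q$, so at most one line has height much smaller than $Q^{1/2}$. Such a line can contribute as much as $Q^{-3/2}$ to the norm, which leads to $\tau=3$. All the other lines together contribute $Q^{-2+\varepsilon}$.

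\subsubsection{The choice of $h'$}
If there is a line of small height, we move $h$ only by the stabilizer of a vector on that line. The line then cancels term by term in $\theta_h-\theta_{h'}$. The stabilizer is a ternary orthogonal group, and Siegel's mass formula shows that the count is large on average over it. This provides $h'$.

\subsubsection{Relation to earlier methods}
Bounding a Fourier coefficient of a theta series through its Petersson norm and a Poincar\'e series is classical; see for example \cite{Duk05}. Khayutin, Nelson and Steiner \cite{KNS24} estimate the $L^2$-norm of a difference of two quaternionic theta kernels by counting lattice points, and Steiner \cite{Ste22} applies their estimate to diameters. Congruences for traces modulo $\q^2$ are used in \cite{SX91} and \cite{KV23}. Our use of Weil's bound to reduce the loss from exceptional eigenvalues follows the density arguments that go back to \cite{DI82}. What we add is the isolation of the single short line and its removal by the choice of $h'$.

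\subsection{Outline of the Paper}
The test functions are constructed in \S\ref{sec2}. In \S\ref{sec3} we relate $J(h)$ to the counting problem and state the two estimates on which Theorem \ref{B} rests.

The first estimate bounds $J(h)-J(h')$. Its proof combines the norm of $\theta_h-\theta_{h'}$ (\S\ref{sec4}), the norm of $P$ (\S\ref{sec5}), and the decay of matrix coefficients (\S\ref{sec6}). The second estimate is the lower bound on average, proved in \S\ref{sec7}. The results above are deduced in \S\ref{sec8}.

\subsection{Notation}
\subsubsection{Number fields}\label{box}
Let $n=[k:\mathbb Q]$ and let $\A$ be the adele ring of $k$. We write $|\cdot|_v$ for the normalized modulus of $k_v$ and $|\cdot|_{\A}$ for the idelic modulus. On $\mathbb R$ and $\mathbb C$, the symbol $|\cdot|$ is the ordinary absolute value. At a finite place, $\mathfrak p_v$ is the maximal ideal of $\oo_v$ and $q_v$ is its norm. Let $\psi=\prod\psi_v$ be the standard character of $k\backslash\A$. For finite $v$, the character $\psi_v$ is trivial on $\oo_v$. Additive measures are self-dual.

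An \emph{adelic box} is a product of closed balls in the fields $k_v$, almost all equal to $\oo_v$. We use the standard fact that a box of volume $\mathcal V$ contains $\asymp\mathcal V$ elements of $k$, once $\mathcal V$ is large in terms of $k$.

\subsubsection{The quadratic space}
Let $\nr$, $\tr$ and $x\mapsto\bar x$ denote the reduced norm, the reduced trace and the standard involution of $B$. Put $(x,y)=\tr(x\bar y)$. The form $\nr$ is anisotropic, so $[\SO(B)]$ is compact, where $[H]$ stands for $H(k)\backslash H(\A)$. For archimedean $v\notin S$ put $\|x\|_v=(2\nr x)^{1/2}$.

For finite $v$, let $\OO_v^\sharp\supset\OO_v$ be the dual of $\OO_v$ under $\psi_v((\cdot,\cdot))$. We call $v$ \emph{good} if $v\nmid2$, $v$ is unramified over $\mathbb Q$, and $\OO_v\simeq\mathrm M_2(\oo_v)$. In that case $\OO_v^\sharp=\OO_v$. The finitely many other finite places are \emph{bad}.

\subsubsection{The group $\SL_2$}
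Let $G=\SL_2$, and write
\[
\mathbf n(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\quad
\mathbf n^-(z)=\begin{pmatrix}1&\\z&1\end{pmatrix},\quad
\mathbf a(t)=\begin{pmatrix}t&\\&t^{-1}\end{pmatrix},\quad
w=\begin{pmatrix}&1\\-1&\end{pmatrix}.
\]
Let $N$ and $A$ be the groups formed by the $\mathbf n(b)$ and the $\mathbf a(t)$. The bottom row $(c,d)$ identifies $N(k_v)\backslash G(k_v)$ with $k_v^2\setminus\{0\}$. We give it the measure $dc\,dd$, and this fixes the Haar measure on $G(\A)$. For real or complex $v$, let $K_v$ be $\SO(2)$ or $\mathrm{SU}(2)$ respectively, and put $K_S=\prod_{v\in S}K_v$. Norms and inner products of automorphic functions are taken in $L^2([G])$.

\subsubsection{Constants}
Implied constants may depend on $k$, $B$, $\OO$, the isomorphisms $B_v\simeq \mathrm M_2(k_v)$, and $\varepsilon$. They never depend on $\q$, $T$ or $h$. In \S\S\ref{sec2}--\ref{sec7} we assume that $Q$ is large.

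\section{Choice of the Test Functions}\label{sec2}

\subsection{Parameters}
Let $\varrho$ be an idele generating $\q$, with $\varrho_v=1$ at all places not dividing $\q$. Let $T$ be an idele whose components $T_v$ are real and at least $1$ for $v\in S$, and equal to $1$ elsewhere. We assume that
\[
X:=|T|_{\A}\in[Q^{5/2},Q^3].
\]
Define ideles $t$ and $y$, equal to $1$ outside $S$, by
\[
t_v=T_v^{-2\log Q/\log X},\qquad y_v=(t_vT_v)^{-1}\qquad(v\in S).
\]
Then
\begin{equation}\label{ty}
0<t_v\le1,\qquad0<y_v\le1,\qquad|t|_{\A}=Q^{-2},\qquad|y|_{\A}=Q^2/X.
\end{equation}

Fix an ideal $\mathfrak e$ whose prime divisors are exactly the bad places, such that $\mathfrak e\nr(\OO_v^\sharp)\subset\oo_v$ for all finite $v$. Put $\mathfrak n=\q\mathfrak e$, and let $U=\prod U_v$ be the group of matrices in $G(\widehat\oo)$ whose bottom row $(c,d)$ satisfies
\[
c\equiv0\pmod{\mathfrak n^2},\qquad d\equiv1\pmod{\mathfrak n}.
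\]

\subsection{The Theta Series}
The Weil representation $\omega$ of $G(k_v)$ on Schwartz functions on $B_v$ is given by
\begin{gather*}
\omega(\mathbf n(b))f(x)=\psi_v(b\nr x)f(x),\qquad\omega(\mathbf a(\lambda))f(x)=|\lambda|_v^2f(\lambda x),\\
\omega(w)f(x)=\pm\int_{B_v}f(x')\psi_v((x,x'))\,dx';
\end{gather*}
see \cite[\S1]{JL70}. We take $f=\otimes f_v$ with
\[
f_v=\mathbf 1_{1+\varrho_v\OO_v}\quad(v<\infty),\qquad f_v(x)=\exp\big(-\pi[k_v:\mathbb R]\,\|x\|_v^2\big)\quad(v\mid\infty).
\]
For $v\mid\infty$, the Gaussian $f_v$ is an eigenvector of $K_v$, and it is fixed by $K_v$ if $v\in S$.

For finite $v$, the function $f_v$ is fixed by $U_v$. Indeed, $U_v$ is generated by $\mathbf n(\oo_v)$, $\mathbf n^-(\mathfrak n_v^2)$, and the $\mathbf a(\lambda)$ with $\lambda$ a unit congruent to $1$ modulo $\mathfrak n_v$. The first and third kinds clearly fix $f_v$. The second kind does so because $\omega(w)f_v$ is supported on $\varrho_v^{-1}\OO_v^\sharp$.

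For $h\in\SO(B)(\A)$ define
\[
\theta_h(\sigma)=\sum_{x\in B}(\omega(\sigma)f)(h^{-1}x),\qquad\sigma\in G(\A).
\]
By Poisson summation this function is left $G(k)$-invariant. Since $\nr$ is anisotropic, its constant term along $N$ is $(\omega(\sigma)f)(0)$, which does not depend on $h$. Hence $\theta_h-\theta_{h'}$ is cuspidal for any $h$ and $h'$.

\subsection{The Poincar\'e Series}
For finite $v$, let $\Psi_v$ be supported on $N(k_v)U_v$, with $\Psi_v(\mathbf n(b)u)=\psi_v(b)$ for $u\in U_v$.

For $v\mid\infty$, fix a nonzero smooth function $\eta_v\ge0$ on $k_v^2$, supported in $|\xi-1|+|z|\le\varepsilon_0$. Here $\varepsilon_0>0$ is a sufficiently small constant. Put
\[
\Psi_v\big(\mathbf n(b)\mathbf a(t_v\xi)\mathbf n^-(z)\big)=\psi_v(b)\eta_v(\xi,z),
\]
and extend $\Psi_v$ by zero. With $\Psi=\otimes\Psi_v$, the series
\[
P(\sigma)=\sum_{\gamma\in N(k)\backslash G(k)}\Psi(\gamma\sigma)
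\]
is smooth and compactly supported on $[G]$. We have
\begin{equation}\label{volU}
\vol\big(N(\A_\fin)\backslash N(\A_\fin)U\big)\asymp Q^{-3}.
\end{equation}

\subsection{Heights of Lines}
For finite $v$ put $R_v=\oo_v+\varrho_v\OO_v^\sharp$. For nonzero $x\in B_v$ define
\[
\Ht_v(x)=\min\{|\lambda|_v:\ x\in\lambda R_v\}\quad(v<\infty),\qquad\Ht_v(x)=\|x\|_v^{[k_v:\mathbb R]}\quad(v\mid\infty).
\]
A \emph{line} is a one-dimensional $k$-subspace $\ell=kx$ of $B$. Its height with respect to $h\in\SO(B)(\A)$ is
\[
\Ht_h(\ell)=\prod_v\Ht_v(h_v^{-1}x).
\]
By the product formula this is independent of the choice of $x$.

\section{The Comparison of Two Counting Problems}\label{sec3}

For $\lambda>0$ and $h\in\SO(B)(\A)$ consider the weighted count
\[
\mathcal N_\lambda(h)=\sum_{\substack{x\in B\\ \nr x=1}}\ \prod_{v<\infty}f_v(h_v^{-1}x)\prod_{v\mid\infty}f_v(\lambda T_v^{-1}h_v^{-1}x)
\]
and the integral
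\[
J(h)=\int_{[G]}\theta_h(\sigma\mathbf a(y))\,\overline{P(\sigma)}\,d\sigma .
\]

\begin{lemma}\label{unfold}
We have
\[
QX^{-2}\mathcal N_2(h)\ll\re J(h)\ll QX^{-2}\mathcal N_{1/2}(h).
\]
\end{lemma}

\begin{proof}
Unfolding $P$ and integrating over $[N]$ gives
\[
J(h)=\sum_{\nr x=1}\int_{N(\A)\backslash G(\A)}(\omega(\sigma\mathbf a(y))f)(h^{-1}x)\,\overline{\Psi(\sigma)}\,d\sigma.
\]
The finite part of the integral is $\prod_{v<\infty}f_v(h_v^{-1}x)$ times the volume \eqref{volU}.

Let $v\mid\infty$. In the coordinates $\sigma=\mathbf a(t_v\xi)\mathbf n^-(z)$ the measure is $|t_v|_v^{-2}|\xi|_v^{-3}d\xi\,dz$, and
\[
\sigma\mathbf a(y_v)=\mathbf a(\xi/T_v)\,\mathbf n^-(zy_v^2).
\]
Since $y_v\le1$, we can write $\mathbf n^-(zy_v^2)=\mathbf n(b)\mathbf a(\xi')\kappa$ with $\kappa\in K_v$, where $b$, $\xi'-1$ and $\kappa-1$ are all $O(\varepsilon_0)$. Hence, for $x_v\in B_v$ of norm one,
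\[
(\omega(\sigma\mathbf a(y_v))f_v)(x_v)=\psi_v(b\xi^2T_v^{-2})\,\chi_v(\kappa)\,|\xi\xi'/T_v|_v^2\,f_v(\xi\xi'x_v/T_v),
\]
where $\chi_v$ is the character by which $K_v$ acts on $f_v$. The first two factors are $1+O(\varepsilon_0)$, and $1/2\le|\xi\xi'|\le2$. For small $\varepsilon_0$, the product of all these phases has real part at least $1/2$. The lemma follows because $Q^{-3}|t|_{\A}^{-2}=Q$.
\end{proof}

\begin{defn}
Let $c_0>0$ be a constant. Two points $h,h'\in\SO(B)(\A)$ are \emph{$c_0$-matched} if every line $\ell$ satisfies at least one of the following conditions:
\begin{enumerate}
\item $h^{-1}x=h'^{-1}x$ for all $x\in\ell$;
\item $\Ht_h(\ell)\ge c_0Q^{1/2}$ and $\Ht_{h'}(\ell)\ge c_0Q^{1/2}$.
\end{enumerate}
\end{defn}

Theorem \ref{B} will follow from the next two estimates.

\begin{prop}\label{diff}
If $h$ and $h'$ are $c_0$-matched, then
\[
J(h)-J(h')\ll_{c_0}Q^{-3/2+\varepsilon}\,(Q^2/X)^{1-2\vartheta}.
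\]
\end{prop}

\begin{prop}\label{avg}
Let $\alpha\in B$ be nonzero, and let $H$ be its stabilizer in $\SO(B)$. If $\Ht_h(k\alpha)\le Q$, then
\[
\int_{[H]}\mathcal N_2(uh)\,du\gg X^2Q^{-3-\varepsilon},
\]
uniformly in $\alpha$ and $h$. Here $du$ is the invariant probability measure.
\end{prop}

\section{The Geometric Side: the Mean Square of the Theta Series}\label{sec4}

This section proves the following bound.

\begin{prop}\label{L2}
If $h$ and $h'$ are $c_0$-matched, then $\|\theta_h-\theta_{h'}\|^2\ll_{c_0}Q^{-4}\log Q$.
\end{prop}

\subsection{Counting Lines}

\begin{lemma}\label{lines}
Let $h\in\SO(B)(\A)$. Any two distinct lines $\ell,\ell'$ satisfy
\begin{equation}\label{repel}
\Ht_h(\ell)\gg1,\qquad\Ht_h(\ell)\Ht_h(\ell')\gg Q.
\end{equation}
Moreover, for all $Y>0$,
\begin{equation}\label{count}
\#\{\ell:\ \Ht_h(\ell)\le Y\}\ll1+Y^2Q^{-1}+Y^4Q^{-3}.
\end{equation}
\end{lemma}

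\begin{proof}
Multiplying $h$ on the left by a rational element only permutes the lines. We may therefore take $h$ in a fixed compact set.

Let $x_1,\dots,x_j\in B$ be linearly independent over $k$, and let $\xi\in k^\times$ be a nonzero coordinate of $x_1\wedge\dots\wedge x_j$ in a fixed basis of $\bigwedge^jB$. At finite places $\bigwedge^jR_v\subset\varrho_v^{j-1}\bigwedge^j\OO_v^\sharp$. So at every place
\[
|\xi|_v\le C_v|\varrho_v|_v^{j-1}\prod_{i=1}^j\Ht_v(h_v^{-1}x_i),
\]
with fixed constants $C_v$, almost all equal to $1$. The product formula gives
\begin{equation}\label{wedge}
\prod_{i=1}^j\Ht_h(kx_i)\gg Q^{j-1}.
\end{equation}
The cases $j=1$ and $j=2$ are \eqref{repel}.

Now consider the lattice $\Lambda=\{x\in B:\ h_v^{-1}x\in R_v\text{ for all }v<\infty\}$, with the norm $\|x\|=\max_{v\mid\infty}\|h_v^{-1}x\|_v$. Every nonzero $x\in\Lambda$ satisfies $\Ht_h(kx)\le\|x\|^n$. Conversely, for a line $\ell=kx_0$, the conditions $\lambda x_0\in\Lambda$ and $\|\lambda x_0\|\le\rho$ define an adelic box of volume $\asymp\rho^n/\Ht_h(\ell)$. Hence there is $\rho\asymp Y^{1/n}$ such that each line of height at most $Y$ contains a nonzero element of
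\[
\Lambda(\rho)=\{x\in\Lambda:\ \|x\|\le\rho\}.
\]

Let $\mu_j$ be the least radius for which $\Lambda(\mu_j)$ spans a $k$-subspace of dimension at least $j$. By \eqref{wedge}, $(\mu_1\cdots\mu_j)^n\gg Q^{j-1}$. If $\rho<\mu_2$, there is at most one line to count. Suppose that $\rho\ge\mu_2$. The $i$-th successive minimum of the $\mathbb Z$-lattice $\Lambda$ is at least $\mu_{\lceil i/n\rceil}$, so
\[
\#\Lambda(\rho)\ll\prod_{j=1}^4\Big(1+\frac\rho{\mu_j}\Big)^n\ll\max_{2\le j\le4}\frac{\rho^{jn}}{(\mu_1\cdots\mu_j)^n}\ll\max_{2\le j\le4}\frac{Y^j}{Q^{j-1}}.
\]
This proves \eqref{count}.
\end{proof}

\subsection{Local Estimates}
Let $r=(c,d)\in k_v^2$ be nonzero. For finite $v$, choose $s=s_v(r)\in k_v^\times$ with
\[
|s|_v=\max\big(|c/\varrho_v|_v,\ |d\varrho_v|_v\big),\qquad\text{and put}\quad\Xi_{r,v}=\mathbf 1_{d+s\OO_v^\sharp}.
\]
For archimedean $v$, put $s=s_v(r)=(|c|^2+|d|^2)^{1/2}$ and $\Xi_{r,v}(x)=f_v(x/s)$.

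\begin{lemma}\label{point}
If $\sigma\in G(k_v)$ has bottom row $r$, then
\[
|(\omega(\sigma)f_v)(x)|\le|\varrho_v|_v^2\,|s_v(r)|_v^{-2}\,\Xi_{r,v}(x).
\]
\end{lemma}

\begin{proof}
If $v\mid\infty$, then $\sigma\in N(k_v)\mathbf a(1/s)K_v$, and equality holds. Let $v$ be finite, and drop it from the notation.

Suppose first that $|c|\le|d\varrho^2|$. Then $|s|=|d\varrho|$ and $\sigma\in N\mathbf a(1/d)\mathbf n^-(z)$, where $z=c/d\in\varrho^2\oo$. Since $\mathbf n^-(z)=w^{-1}\mathbf n(-z)w$, we have
\[
(\omega(\mathbf n^-(z))f)(x)=\vol(\varrho\OO)\int_{\varrho^{-1}\OO^\sharp}\psi\big(-z\nr x'+(1-x,x')\big)\,dx'.
\]
This has modulus at most $1$. On the domain of integration, $\psi(-z\nr x')$ is invariant under translation by $\varrho^{-1}\OO$. So the integral vanishes unless $x\in1+\varrho\OO^\sharp$. Applying $\mathbf a(1/d)$ gives the claim.

Suppose next that $|c|>|d\varrho^2|$. Then $|s|=|c/\varrho|$ and $\sigma\in N\mathbf a(-1/c)w\mathbf n(b)$, where $b=d/c\in\varrho^{-2}\oo$. For $x'\in\varrho\OO$ we have $\psi(b\nr x')=1$. Therefore
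\[
|(\omega(w\mathbf n(b))f)(x)|=\Big|\int_{\varrho\OO}\psi\big((x+b,x')\big)\,dx'\Big|\le|\varrho|^4\,\mathbf 1_{\varrho^{-1}\OO^\sharp}(x+b).
\]
Applying $\mathbf a(-1/c)$ gives the claim.
\end{proof}

\begin{lemma}\label{locint}
Let $j\in\{0,3\}$, and let $x\in B_v$ be nonzero. Then
\[
\int_{k_v^2}|s_v(r)|_v^{-4-j}\,\Xi_{r,v}(x)\,dr\le C_v\,|\varrho_v|_v\,\big(|\varrho_v|_v\Ht_v(x)\big)^{-2-j},
\]
where $C_v$ is independent of $\q$ and $x$, and $C_v=(1-q_v^{-2})^{-1}$ for good $v$.
\end{lemma}

\begin{proof}
For $v\mid\infty$ the integral converges and depends only on $\|x\|_v$, so the claim follows by scaling $r$.

Let $v$ be finite, and fix the value of $|s|_v$. Then $c$ lies in a set of measure at most $|s\varrho_v|_v$. The condition $d\in x+s\OO_v^\sharp$ confines $d$ to a set of measure at most $|s|_v\vol(k_v\cap\OO_v^\sharp)$, and the last volume is $1$ for good $v$. Since $|d|_v\le|s/\varrho_v|_v$, this condition also forces $x\in(s/\varrho_v)R_v$, that is, $|s|_v\ge|\varrho_v|_v\Ht_v(x)$. It remains to sum a geometric series over $|s|_v$.
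\end{proof}

\subsection{Proof of Proposition \ref{L2}}
For the bottom row $r$ of $\sigma\in G(\A)$, write $s(r)=(s_v(r))_v$ and $\Xi_r=\otimes\Xi_{r,v}$. For $\lambda\in k^\times$ we have
\begin{equation}\label{scale}
|s(\lambda r)|_{\A}=|s(r)|_{\A},\qquad\Xi_{\lambda r}(\lambda x)=\Xi_r(x).
\end{equation}
The number $|s(r)|_{\A}$ is the usual adelic height of the bottom row of $\sigma\mathbf a(\varrho)^{-1}$. By reduction theory, there is thus a constant $C$, depending only on $k$, such that the set where $|s(r)|_{\A}\le C$ meets every $G(k)$-orbit.

On this set,
\begin{equation}\label{few}
\sum_{x\in B}\Xi_r(h^{-1}x)\ll1.
\end{equation}
Indeed, we may take $h$ in a fixed compact set. By \eqref{scale}, we may also suppose that the finite part of $s(r)$ lies in a fixed compact set of finite ideles and that $s_v(r)\ll1$ for $v\mid\infty$. The sum is then that of a Gaussian of bounded width over a coset of a lattice whose minimum is bounded below.

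Let $\mathcal L$ be the set of lines on which $h^{-1}$ and $h'^{-1}$ differ. The terms from the other lines, and the term $x=0$, cancel in $\theta_h-\theta_{h'}$. By Lemma \ref{point} and \eqref{few}, when $|s(r)|_{\A}\le C$ we have
\[
|\theta_h(\sigma)-\theta_{h'}(\sigma)|^2\ll Q^{-4}|s(r)|_{\A}^{-4}\sum_{\ell\in\mathcal L}\ \sum_{0\ne x\in\ell}\big(\Xi_r(h^{-1}x)+\Xi_r(h'^{-1}x)\big).
\]
We integrate this over the part of $A(k)N(k)\backslash G(\A)$ where $|s(r)|_{\A}\le C$, which covers $[G]$. By symmetry it suffices to treat the terms involving $h$.

Choose a generator $x_\ell$ of each line. By \eqref{scale}, the sum over the multiples of $x_\ell$ unfolds the quotient by $A(k)$. We obtain
\[
Q^{-4}\sum_{\ell\in\mathcal L}\int_{\substack{r\in N(\A)\backslash G(\A)\\ |s(r)|_{\A}\le C}}|s(r)|_{\A}^{-4}\,\Xi_r(h^{-1}x_\ell)\,dr .
\]
Replace the cutoff by the weight $(C/|s(r)|_{\A})^j$, with $j=0$ or $j=3$. The integral then factors, and Lemma \ref{locint} bounds the last display by
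\[
\ll Q^{-5}\sum_{\ell\in\mathcal L}\min\Big\{\Big(\frac Q{\Ht_h(\ell)}\Big)^2,\Big(\frac Q{\Ht_h(\ell)}\Big)^5\Big\}.
\]
Every line in $\mathcal L$ has height at least $c_0Q^{1/2}$. By \eqref{count}, the lines with height in $[Y,2Y]$ contribute $O_{c_0}(Q)$ to the sum if $c_0Q^{1/2}\le Y\le Q$, and $O(Q^2/Y)$ if $Y\ge Q$. Hence the sum is $O_{c_0}(Q\log Q)$. \qed

\section{The Geometric Side: Kloosterman Integrals}\label{sec5}

\begin{prop}\label{Pnorm}
For each fixed left-invariant differential operator $\mathcal D$ on $\prod_{v\mid\infty}G(k_v)$, we have $\|\mathcal DP\|^2\ll_{\mathcal D}Q^{1+\varepsilon}$.
\end{prop}

The function $\mathcal DP$ is the Poincar\'e series formed from $\mathcal D\Psi$. For $v\mid\infty$,
\[
\Psi_v\big(\mathbf a(t_v)\mathbf n(b)\mathbf a(\xi)\mathbf n^-(z)\big)=\psi_v(t_v^2b)\,\eta_v(\xi,z).
\]
Since $t_v\le1$, each left-invariant derivative of $\Psi_v$ is bounded uniformly in $t_v$. The argument below uses only the support, the boundedness and the $N$-equivariance of the archimedean factors. We may therefore suppose that $\mathcal D=1$.

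We unfold and use the Bruhat decomposition. An element $\mathbf a(\lambda)$ of the small cell survives the integration over $[N]$ only if $\lambda^2=1$. By \eqref{ty} and \eqref{volU}, it then contributes $O(Q)$. Thus
\begin{equation}\label{bruhat}
\|P\|^2=O(Q)+\sum_{c\in k^\times}\prod_v\mathcal I_v(c),\qquad\mathcal I_v(c)=\int_{G(k_v)}\Psi_v(\gamma_c\sigma)\overline{\Psi_v(\sigma)}\,d\sigma,
\end{equation}
where $\gamma_c=\left(\begin{smallmatrix}&-1/c\\c&\end{smallmatrix}\right)$.

\subsection{Local Estimates: Finite Places}

\begin{lemma}\label{kl}
Let $v$ be finite. Then $\mathcal I_v(c)=0$ unless $c\in\mathfrak n_v^2$, and
\[
|\mathcal I_v(c)|\le C_v\,|c|_v^{-1/2}\vol\big(N(k_v)\backslash N(k_v)U_v\big).
\]
One may take $C_v=1$ if $c$ is a unit, $C_v=2$ if $v$ is good, and $C_v\ll1$ if $v$ is bad.
\end{lemma}

\begin{proof}
The integral is the stated volume times $\int_{k_v}\Psi_v(\gamma_c\mathbf n(b))\psi_v(-b)\,db$. The bottom row of $\gamma_c\mathbf n(b)$ is $(c,d)$ with $d=cb$. The integrand vanishes unless this is the bottom row of an element of $U_v$, which requires $c\in\mathfrak n_v^2$. If that element has upper left entry $a$, then $ad\equiv1\pmod c$ and $\Psi_v(\gamma_c\mathbf n(b))=\psi_v(-a/c)$. The integral over $b$ is therefore $\vol(\oo_v)\le1$ times
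\[
\sum_{\substack{d\in(\oo_v/c\oo_v)^\times\\ d\equiv1\bmod\mathfrak n_v}}\psi_v\Big(-\frac{d+d^{-1}}c\Big).
\]

Let $e$ be the valuation of $c$. The case $e=0$ is trivial. If $e=1$, then $v\nmid\mathfrak n$, and Weil's bound gives $2q_v^{1/2}$.

Let $e\ge2$ and $m=\lfloor e/2\rfloor$. Since $\mathfrak p_v^m\subset\mathfrak n_v$, the sum runs over full classes modulo $\mathfrak p_v^m$. Replace $d$ by $d(1+z)$ and average over $z\in\mathfrak p_v^{e-m}$. This shows that a class contributes zero unless $z\mapsto\psi_v((d-d^{-1})z/c)$ is trivial on $\mathfrak p_v^{e-m}$.

At a bad place this leaves $O(1)$ classes, each with $q_v^{e-m}\ll q_v^{e/2}$ terms. At a good place it leaves at most the two classes $d\equiv\pm1$. Each of them contributes $q_v^{e/2}$ in modulus: the summand is constant when $e$ is even, and gives $q_v^m$ times a quadratic Gauss sum when $e$ is odd.
\end{proof}

\subsection{Local Estimates: Archimedean Places}

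\begin{lemma}\label{klinf}
Let $v\mid\infty$. Then $\mathcal I_v(c)=0$ unless $|c|_v\ll|t_v|_v^{-2}$, and $\mathcal I_v(c)\ll|t_v|_v^{-2}|c|_v^{-1}$.
\end{lemma}

\begin{proof}
Let $r'$ and $r$ be the top and bottom rows of $\sigma$. The bottom row of $\gamma_c\sigma$ is $cr'$. On the support of the integrand, the Euclidean norms therefore satisfy $\|r\|\asymp t_v^{-1}$ and $\|r'\|\asymp(t_v|c|)^{-1}$. The first claim follows from $1=\det\sigma\le\|r\|\|r'\|$.

The row $r$ ranges over a set of measure $O(|t_v|_v^{-2})$. For fixed $r$ we have $r'=r'_0+br$, and $b$ is confined to a ball of radius $O(1/|c|)$. This gives the second claim.
\end{proof}

\subsection{Proof of Proposition \ref{Pnorm}}
By Lemmas \ref{kl} and \ref{klinf}, the term of \eqref{bruhat} indexed by $c$ is $O(Q\,\mathrm N(c\oo)^{-1/2+\varepsilon})$, where $\mathrm N$ denotes the norm of an ideal. The term vanishes unless $c\oo=\mathfrak n^2\mathfrak b$ with $\mathfrak b$ integral, and $|c|_v\ll|t_v|_v^{-2}$ for all $v\mid\infty$. By \eqref{ty}, these conditions force $\mathrm N\mathfrak b\ll Q^2$. By Dirichlet's unit theorem, each $\mathfrak b$ arises from $O((\log Q)^n)$ values of $c$. The sum over $c$ is thus
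\[
\ll Q^{1+\varepsilon}\sum_{\mathrm N\mathfrak b\ll Q^2}(Q^2\,\mathrm N\mathfrak b)^{-1/2}\ll Q^{1+\varepsilon}.
\]
This proves the proposition. \qed

\section{The Spectral Side: Proof of Proposition \ref{diff}}\label{sec6}

Let $\Omega\ge0$ be the Casimir operator of $K_S$, and put $\mathcal S(P)=\|(1+\Omega)^{2n}P\|$. We need the usual decay of matrix coefficients in the following form.

\begin{lemma}\label{decay}
Let $F\in L^2([G])$ be cuspidal and right $K_S$-invariant. Then
\[
\int_{[G]}F(\sigma\mathbf a(y))\,\overline{P(\sigma)}\,d\sigma\ll|y|_{\A}^{1-2\vartheta-\varepsilon}\,\|F\|\,\mathcal S(P).
\]
\end{lemma}

\begin{proof}
The cuspidal subspace is an orthogonal sum of irreducible representations $\pi$ of $\prod_{v\in S}G(k_v)$. Each of them occurs in the restriction of a unitary cuspidal representation of $\GL_2(\A)$; see \cite{LL79}. Only spherical $\pi$ contribute. Their local factors are unitarily induced from $\mathbf a(\lambda)\mapsto|\lambda|_v^{2\nu_v}$, where $\nu_v\in i\mathbb R$ or $0<\nu_v\le\vartheta$.

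Realize $\pi$ on functions on $K_S$, so that the spherical unit vector is the constant function $\mathbf 1$. The inner product is $\int_{K_S}\phi\,\overline{I\phi'}$, where $I$ is the normalized intertwining operator at the complementary series factors and the identity at the other factors. The operator $I$ acts on each $K_S$-type by a scalar in $(0,1]$. Hence $\|I\phi'\|_{L^2(K_S)}\le\|\phi'\|_\pi$, and the Sobolev inequality on $K_S$ gives
\[
\sup|I\phi'|\ll\|(1+\Omega)^{2n}\phi'\|_\pi .
\]

On the other hand, let $(c,d)$ denote the bottom row of $\kappa\in K_v$. Then
\[
\int_{K_S}|\pi(\mathbf a(y))\mathbf 1|=\prod_{v\in S}\int_{K_v}\|(cy_v,d/y_v)\|^{-[k_v:\mathbb R](1+2\re\nu_v)}\,d\kappa\ll|y|_{\A}^{1-2\vartheta-\varepsilon},
\]
as one sees by splitting each integral at $|d|=y_v^2$. These two bounds prove the lemma for a single $\pi$. Summing over $\pi$ with the Cauchy--Schwarz inequality completes the proof.
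\end{proof}

\begin{proof}[Proof of Proposition \ref{diff}]
The function $F=\theta_h-\theta_{h'}$ is cuspidal and $K_S$-invariant. Proposition \ref{L2} gives $\|F\|\ll Q^{-2+\varepsilon}$, and Proposition \ref{Pnorm} gives $\mathcal S(P)\ll Q^{1/2+\varepsilon}$. Now apply Lemma \ref{decay}, with $|y|_{\A}=Q^2/X\ge Q^{-1}$.
\end{proof}

\section{The Average over a Stabilizer: Proof of Proposition \ref{avg}}\label{sec7}

Put $F_v=f_v$ for finite $v$, and $F_v(x)=f_v(2x/T_v)$ for $v\mid\infty$. Let $\alpha_v\in B_v^\times$ and $\beta\in k_v$ satisfy $\beta^2\ne4\nr\alpha_v$. Define the local density
\[
D_v(\beta,\alpha_v)=\int_{\substack{\nr x=1\\(x,\alpha_v)=\beta}}F_v(x)\,\Big|\frac{dx}{d\nr(x)\wedge d(x,\alpha_v)}\Big|_v .
\]
It satisfies
\begin{equation}\label{homog}
D_v(\lambda\beta,\lambda\alpha_v)=|\lambda|_v^{-1}D_v(\beta,\alpha_v)\qquad(\lambda\in k_v^\times).
\end{equation}

\subsection{Siegel's Formula}
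Let $\alpha$ and $H$ be as in Proposition \ref{avg}. Thus $H=\SO(\alpha^\perp)$ is the special orthogonal group of an anisotropic ternary form. For $\beta\in k$ with $\Delta=\beta^2-4\nr\alpha\ne0$, let
\[
Y_\beta=\{x:\ \nr x=1,\ (x,\alpha)=\beta\}.
\]
Orthogonal projection identifies $Y_\beta$ with the quadric of vectors in $\alpha^\perp$ of norm $-\Delta/(4\nr\alpha)$.

Suppose that $Y_\beta$ has points over every $k_v$. Then $\Delta$ is not a square in $k$. Otherwise, at a place where $B$ ramifies, an element $x\bar\alpha$ with $x\in Y_\beta(k_v)$ would have two distinct eigenvalues in $k_v$. Let $\chi_\beta$ be the quadratic character attached to $k(\sqrt\Delta)/k$, with the convention that $\chi_\beta(v)=0$ at ramified places.

Siegel's mass formula for the ternary space $\alpha^\perp$ states that
\begin{multline}\label{siegel}
\int_{[H]}\sum_{x\in Y_\beta(k)}\prod_vF_v(h_v^{-1}u_v^{-1}x)\,du\\
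=L(1,\chi_\beta)\prod_{v\mid\infty}D_v(\beta,h_v^{-1}\alpha)\prod_{v<\infty}\Big(1-\frac{\chi_\beta(v)}{q_v}\Big)D_v(\beta,h_v^{-1}\alpha).
\end{multline}
Here $L(s,\chi_\beta)$ has no archimedean factors. In adelic terms, the Hasse--Minkowski theorem gives a rational point on $Y_\beta$, and by Witt's theorem $H$ acts transitively on $Y_\beta$ over $k$ and over each $k_v$. The stabilizer is the norm one torus of $k(\sqrt\Delta)$. Formula \eqref{siegel} follows by unfolding, since this torus and $H$ both have Tamagawa number $2$; see \cite{Wei82}.

\subsection{Local Estimates}

\begin{lemma}\label{dens}
Let $\alpha_v\in B_v^\times$ satisfy $\Ht_v(\alpha_v)=1$. There is a closed ball $\mathcal U_v\subset k_v$ such that the following holds for all $\beta\in\mathcal U_v$ with $\Delta_v=\beta^2-4\nr\alpha_v\ne0$.
\begin{enumerate}
\item If $v\mid\infty$, then $\mathcal U_v=\{|\beta|\le T_v\}$ and $D_v(\beta,\alpha_v)\gg|T_v|_v$.
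\item If $v$ is good, then $\mathcal U_v$ is a coset of $\varrho_v^2\oo_v$ in $\oo_v$, and $D_v(\beta,\alpha_v)\ge(1-q_v^{-1})|\varrho_v|_v$. If in addition $v\nmid\q$ and $\Delta_v\nr\alpha_v$ is a unit, then $D_v(\beta,\alpha_v)=1+\big(\frac{\Delta_v}{\mathfrak p_v}\big)q_v^{-1}$.
\item If $v$ is bad, then $\mathcal U_v$ lies in a fixed compact set, $\vol\mathcal U_v\gg|\varrho_v|_v^2$, and $D_v(\beta,\alpha_v)\gg|\varrho_v|_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Archimedean places.} If $v\notin S$, then $T_v=1$, $\nr\alpha_v=1/2$, and $F_v$ is constant on the sphere $\nr x=1$. The density is a fixed positive multiple of $(2-\beta^2)^{1/2}$.

If $v\in S$, we use the action of $K_v\times K_v$ to arrange that $(x,\alpha_v)=a_1x_{11}+a_2x_{22}$ with $|a_2|\le|a_1|\asymp1$. The measure on the fibre is then $\asymp|x_{12}|_v^{-1}dx_{12}\,dx_{22}$. On the region $|x_{22}|\le T_v\le|x_{12}|\le2T_v$, the two equations give $x_{11},x_{21}\ll T_v$, so $F_v(x)\gg1$. This region has measure $\asymp|T_v|_v$.

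\smallskip
\emph{Good places not dividing $\q$.} Here $\alpha_v$ is a primitive element of $\mathrm M_2(\oo_v)$, and we take $\mathcal U_v=\oo_v$. By Hensel's lemma, each nonsingular solution of the two equations modulo $\mathfrak p_v$ contributes $q_v^{-2}$ to the density.

If $\nr\alpha_v$ is a unit, the substitution $x\mapsto x\bar\alpha_v$ turns these solutions into the non-scalar matrices of given trace and determinant. Their number is $q_v^2+\big(\frac{\Delta_v}{\mathfrak p_v}\big)q_v$ if $\Delta_v$ is a unit, and in that case there are no singular solutions. Otherwise their number is $q_v^2-1$.

If $\alpha_v$ has rank one modulo $\mathfrak p_v$, the second equation can be brought to the form $x_{11}\equiv\beta$. There are then $q_v^2$ or $q_v^2-q_v$ solutions, all nonsingular.

\smallskip
\emph{A change of variables.} At the remaining finite places, write $\varrho=\varrho_v$, $x=1+\varrho z$ with $z\in\OO_v$, and $\alpha_v=a+\varrho p$ with $a\in k_v$ and $\tr p=0$. Put
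\[
E_1(z)=\tr z+\varrho\nr z,\qquad E_2(z)=(z,p)-a\nr z.
\]
Then
\[
\nr x=1+\varrho E_1(z),\qquad(x,\alpha_v)=2a+a\varrho E_1(z)+\varrho^2E_2(z).
\]
Since $dx=|\varrho|_v^4\,dz$, it follows that
\begin{equation}\label{change}
D_v(2a+\varrho^2\beta',\alpha_v)=|\varrho|_v\int_{\substack{z\in\OO_v\\E_1(z)=0,\ E_2(z)=\beta'}}\Big|\frac{dz}{dE_1\wedge dE_2}\Big|_v.
\end{equation}

\smallskip
\emph{Good places dividing $\q$.} The elements $a$ and $p$ are integral, and they do not both vanish modulo $\mathfrak p_v$. We take $\mathcal U_v=2a+\varrho^2\oo_v$. Modulo $\mathfrak p_v$, the equation $E_1=0$ defines the space of matrices of trace zero. On that space $E_2$ is either a nonzero linear form or a quadratic polynomial with nondegenerate quadratic part. In both cases every value is taken at no fewer than $q_v^2-q_v$ nonsingular points. So the integral in \eqref{change} is at least $1-q_v^{-1}$ for every $\beta'\in\oo_v$.

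\smallskip
\emph{Bad places.} The condition $\Ht_v(\alpha_v)=1$ confines the pair $a,p$ to a fixed compact set that does not contain the origin. We regard $a$, $p$ and $\varrho\in\oo_v$ as parameters, now allowing $\varrho=0$.

For each value of the parameters there is $z\in\OO_v$ with $E_1(z)=0$ at which $dE_1\wedge dE_2\ne0$. Indeed, if $p\ne0$ we may take $z=0$. If $p=0$, then $a\ne0$, and any non-scalar solution of $E_1(z)=0$ will do. Such solutions exist near $0$, where this equation defines a three-dimensional manifold.

By the implicit function theorem, the integral in \eqref{change} is bounded below for $\beta'$ in some ball, uniformly over a neighbourhood of the given parameters. Finitely many such neighbourhoods cover the parameter space. This proves (3).
\end{proof}

\subsection{Proof of Proposition \ref{avg}}
Write $\Ht=\Ht_h(k\alpha)$. By \eqref{repel} and the hypothesis, $1\ll\Ht\le Q$. Choose an idele $\lambda$ such that $\alpha_v=\lambda_v^{-1}h_v^{-1}\alpha$ satisfies $\Ht_v(\alpha_v)=1$ for all $v$. Then $|\lambda|_{\A}=\Ht$.

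Let $\mathcal U_v$ be given by Lemma \ref{dens}. The adelic box $\prod\lambda_v\mathcal U_v$ has volume $\gg\Ht XQ^{-2}\gg Q^{1/2}$. By \S\ref{box}, it contains
\begin{equation}\label{traces}
\gg\Ht XQ^{-2}
\end{equation}
elements $\beta\in k$ with $\Delta\ne0$. Fix one of them. All its local densities are positive, so \eqref{siegel} applies.

Put $\zeta=\Delta\nr\alpha\in k^\times$. The quantity $|\zeta\lambda_v^{-4}|_v$ is at most $1$ at good places, $O(1)$ at bad places, and $O(|T_v|_v^2)$ at archimedean places. By the product formula,
\[
\prod_{v\text{ good}}|\zeta\lambda_v^{-4}|_v^{-1}\ll\Ht^4X^2\le Q^{10}.
\]
Let $\mathcal P$ consist of the bad places, the places dividing $\q$, and the good places at which $\zeta\lambda_v^{-4}$ is not a unit. Then $\prod_{v\in\mathcal P}q_v\ll Q^{11}$. In particular, $\prod_{v\in\mathcal P}(1-q_v^{-1})^2\gg Q^{-\varepsilon}$.

The character $\chi_\beta$ is unramified at the finite places outside $\mathcal P$, so its conductor has norm $O(Q^{11})$. The Brauer--Siegel theorem for fields of fixed degree \cite{Bra47} gives $L(1,\chi_\beta)\gg Q^{-\varepsilon}$.

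By \eqref{homog}, $D_v(\beta,h_v^{-1}\alpha)=|\lambda_v|_v^{-1}D_v(\beta/\lambda_v,\alpha_v)$. At a finite place outside $\mathcal P$, the factor in \eqref{siegel} is therefore $|\lambda_v|_v^{-1}(1-q_v^{-2})$. At the other places we use the lower bounds of Lemma \ref{dens}. It follows that the right side of \eqref{siegel} is
\[
\gg\Ht^{-1}XQ^{-1-\varepsilon}.
\]
All terms of $\mathcal N_2(uh)$ are nonnegative. Summing over the values of $\beta$ counted in \eqref{traces} proves the proposition. \qed

\section{Proof of Main Results}\label{sec8}

\subsection{Proof of Theorem \ref{B}}
We may assume that $\varepsilon\le1/3$. After decreasing the $T_v$, we may also assume that $X=Q^{\tau+\varepsilon}$, which lies in $[Q^{5/2},Q^3]$.

Let $g\in\Gamma$. Define $h\in\SO(B)(\A)$ by $h_v^{-1}x=xg$ for $v\mid\infty$ and $h_v=1$ for finite $v$. Then
\begin{equation}\label{coset}
\mathcal N_{1/2}(h)=\sum_{\gamma\in\Gamma(\q)g}\ \prod_{v\mid\infty}f_v\Big(\frac{\gamma}{2T_v}\Big).
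\end{equation}

Put $\varepsilon'=\varepsilon/10$. We claim that, for a fixed $c_0>0$, there is a point $h'$ which is $c_0$-matched with $h$ and satisfies
\begin{equation}\label{big}
\mathcal N_2(h')\gg X^2Q^{-3-\varepsilon'}.
\end{equation}

\emph{Case 1: some line $k\alpha$ has $\Ht_h(k\alpha)\le Q^{1/2}$.} By Proposition \ref{avg}, there is $u\in\SO(B)(\A)$ fixing $\alpha$ such that $h'=uh$ satisfies \eqref{big}. The maps $h^{-1}$ and $h'^{-1}$ agree on $k\alpha$, so also $\Ht_{h'}(k\alpha)\le Q^{1/2}$. By \eqref{repel}, every other line has height $\gg Q^{1/2}$ with respect to both $h$ and $h'$.

\emph{Case 2: every line has $\Ht_h(\ell)>Q^{1/2}$.} Fix $v\in S$ and a real number $\xi\ge1$. Let $h_0$ be trivial away from $v$, with $h_{0,v}^{-1}x=\mathbf a(\xi)x$. The height $\Ht_{h_0}(k\cdot1)$ is continuous in $\xi$, is $O(1)$ at $\xi=1$, and tends to infinity with $\xi$. Choose $\xi$ so that it equals $Q^{1/2}$. Proposition \ref{avg}, applied with $\alpha=1$, gives a point $h'=uh_0$ satisfying \eqref{big} and $\Ht_{h'}(k\cdot1)=Q^{1/2}$. By \eqref{repel}, every line has $\Ht_{h'}(\ell)\gg Q^{1/2}$.

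This proves the claim. By Lemma \ref{unfold} and \eqref{big}, we have $\re J(h')\gg Q^{-2-\varepsilon'}$. Since $(\tau-2)(1-2\vartheta)=1/2$, Proposition \ref{diff} gives
\[
J(h)-J(h')\ll Q^{-2+\varepsilon'-(1-2\vartheta)\varepsilon}=o(Q^{-2-\varepsilon'}).
\]
Hence $\re J(h)\gg Q^{-2-\varepsilon'}$ for large $Q$. A second application of Lemma \ref{unfold} yields
\[
\mathcal N_{1/2}(h)\gg X^2Q^{-3-\varepsilon'}\ge1.
\]

Finally, consider the terms of \eqref{coset} with $\|\gamma\|_v>T_vQ^\varepsilon$ for some $v\in S$. Even when summed over all of $\OO$, they contribute $O(X^4\exp(-Q^{2\varepsilon}/4))=o(1)$. So the coset $\Gamma(\q)g$ contains an element of the required size. \qed

\subsection{Proof of Theorem \ref{A} and Corollary \ref{gen}}
The finitely many ideals of bounded norm are absorbed in the implied constants. Let $o=(o_v)\in\mathbb H_S$ be the point fixed by $K_S$. For $\gamma\in\SL_2(k_v)$ we have
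\[
\|\gamma\|_v^2=2\cosh d(o_v,\gamma o_v).
\]
Choose $T_v$ by $\log T_v=[k_v:\mathbb R]\,\delta^{-2}(\tau+\varepsilon)\log Q$. These numbers satisfy the hypothesis of Theorem \ref{B}. Every coset of $\Gamma(\q)$ in $\Gamma$ therefore contains an element $\gamma$ with
\[
d(o,\gamma o)\le2\Big(\sum_{v\in S}\big(\log(T_vQ^\varepsilon)\big)^2\Big)^{1/2}\le\Big(\frac{2\tau}\delta+O(\varepsilon)\Big)\log Q,
\]
where the constant in $O(\varepsilon)$ depends only on $n$.

Any two points of $\mathbb H_S$ lie within bounded distance of $g_1o$ and $g_2o$, for some $g_1,g_2\in\Gamma$. Since $\Gamma(\q)$ is normal in $\Gamma$, the set $g_1^{-1}\Gamma(\q)g_2$ is a coset. Hence
\[
\diam M(\q)\le\Big(\frac{2\tau}\delta+O(\varepsilon)\Big)\log Q+O(1).
\]
Now $\log\vol M(\q)=3\log Q+O(1)$ and $2\tau/3=(5-8\vartheta)/(3-6\vartheta)$. This proves Theorem \ref{A}.

The group $\Gamma(\q)$ is generated by its elements with $d(o,\gamma o)\le2\diam M(\q)+1$. If $S=\{v\}$, then $\delta=[k_v:\mathbb R]$, and these elements satisfy $\|\gamma\|_v^\delta\ll\exp(\delta\diam M(\q))$. Corollary \ref{gen} follows. \qed

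\subsection{Proof of Proposition \ref{low}}
Let $q>1$. We apply the theorem of Kamber and Varj\'u on large roots of small residues \cite[Theorem 1.5]{KV23}, with exponent $2$ and modulus $q^2$. It provides integers $m$ and $\beta$, coprime to $q$, such that
\[
|m|\ll_\varepsilon1,\qquad\beta^2\equiv m\pmod{q^2},\qquad\operatorname{dist}(2\beta,q^2\mathbb Z)\gg_\varepsilon q^{2-\varepsilon}.
\]

Since $\OO$ is maximal, $\nr\OO_p=\mathbb Z_p$ for every prime $p$. Also $\nr(1+p^j\OO_p)=1+p^j\mathbb Z_p$ for $j\ge1$, because $\OO_p$ contains the integers of the unramified quadratic extension of $\mathbb Q_p$. As $B$ is indefinite, $m$ is the norm of an element of $B$. Strong approximation for the norm one group now gives $\alpha\in\OO$ with $\nr\alpha=m$ and $\alpha\equiv\beta\pmod{q^2\OO}$.

Every $\gamma\in\Gamma(q)$ satisfies $2-\tr\gamma=\nr(\gamma-1)\equiv0\pmod{q^2}$. Thus $\tr(\gamma\alpha)\equiv2\beta\pmod{q^2}$, and so $\|\gamma\alpha\|_\infty\gg q^{2-\varepsilon}$. The element $\alpha$ acts on $\mathbb H^2$ as an isometry, reversing orientation if $m<0$, and
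\[
2\cosh d(o,\gamma\alpha o)=\frac{\|\gamma\alpha\|_\infty^2}{|m|}\gg q^{4-2\varepsilon}.
\]
The images of $o$ and $\alpha o$ in $M(q)$ are therefore at distance at least $(4-2\varepsilon)\log q-O(1)$. Since $\vol M(q)\asymp q^3$, the proposition follows. \qed

\end{document}
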